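\documentclass[letterpaper, DIV=15]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage{hyperref}
\setkomafont{disposition}{\normalfont\bfseries}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\calN}{\mathcal N}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calC}{\mathcal C}
\newcommand{\calV}{\mathcal V}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\dist}{dist}

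\begin{document}
\title{On Operations that Create Normality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which operations turn a number with stationary digits into a normal number. Let $\mu$ be an ergodic measure of positive entropy for multiplication by an integer $a\ge2$ modulo one. We prove that $f(x)$ is absolutely normal for $\mu$-almost every $x$ at which $f$ has an irrational derivative. In particular, $\sqrt2\,x$, $x^2$ and $1/x$ are almost surely normal in the base $a$ itself. This extends the theorem of Host and Hochman--Shmerkin to multiplicatively dependent bases, and the theorem of Dayan, Ganguly and Weiss on irrational dilations from independent digits to all ergodic digit processes of positive entropy. We obtain a similar criterion in several variables and answer a question of Hochman on the symmetries of invariant measures. We also show that a map with non-zero derivative leaves the entropy of a typical nonnormal point unchanged only if it multiplies that point by a rational and adds a deterministic number. Finally, positive entropy cannot be weakened to the absence of atoms: we construct a non-atomic ergodic measure under which $x^2$ is almost surely not normal.
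\end{abstract}

\smallskip
\noindent\textbf{Keywords.} Normal numbers; Host's theorem; entropy; deterministic numbers; geometric rigidity.\\
\noindent\textbf{MSC}: Primary 11K16; Secondary 37A35, 37A44, 28A80.

\section{Introduction}

Borel showed in 1909 that almost every real number is normal in every base~\cite{Borel09}. For a given constant such as $\sqrt2$ the question is still out of reach. A large part of the theory~\cite{Bug12} therefore examines a more tractable principle: a bias in the digits of $x$ should vanish under any operation which has no arithmetic reason to retain it. For a change of base, this was established by Cassels and Schmidt~\cite{Cass59,Schmidt60}, and for general digit processes by Host, Lindenstrauss, Hochman and Shmerkin~\cite{Host95,Lin01,HS15}. Within one base, two classical operations do retain the bias, namely multiplication by a non-zero rational~\cite{Wall49} and addition of a deterministic number~\cite{Rauzy76,BD25}. Manai recently proved that every non-constant $C^2$ map which preserves normality is composed of these two~\cite{Manai}. His proof rests on the fact that other maps \emph{create} normality when they are applied to a number with independent digits. We show that independence is not needed for this. Positive entropy is enough.

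We use the following terminology. Let $T_bx=bx \bmod 1$ on $\T=\R/\Z$, which we identify with $[0,1)$. We write $\calV_b(x)$ for the set of weak limit points of the measures $\frac1N\sum_{n<N}\delta_{T_b^nx}$. The number $x$ is \emph{$b$-normal} if $\calV_b(x)$ consists of Lebesgue measure, and \emph{deterministic in base $b$} if all its members have entropy zero. These two sets of numbers are denoted by $\calN_b$ and $\calD_b$, and $\calN=\bigcap_{b\ge2}\calN_b$ is the set of absolutely normal numbers. We have $\calN_b=\calN_{b^k}$ for $k\ge1$. By the theorems of Wall and Rauzy, $\calD_b$ is a vector space over $\Q$ which contains $\Q$, and
\begin{equation}\label{eq:WR}
 x\in\calN_b\quad\Longleftrightarrow\quad rx+c\in\calN_b
 \qquad(r\in\Q\setminus\{0\},\ c\in\calD_b).
\end{equation}
Throughout the paper $a\ge2$ is a fixed integer, and \emph{all logarithms are taken to base $a$}. An \emph{ergodic measure} is a $T_a$-invariant ergodic probability measure. On $\T$, its entropy $h(\mu)$ lies in $[0,1]$ and equals $1$ only for Lebesgue measure. A base $b$ is \emph{independent} of $a$ if $\log b\notin\Q$.

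Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu$ be an ergodic measure with $h(\mu)>0$, and let $f$ be a real Borel function on an open subset of $\R$. The following holds for $\mu$-almost every $x$ at which $f$ is differentiable.
\begin{enumerate}[(i)]
\item If $f'(x)\notin\Q$, then $f(x)$ is absolutely normal.
\item If $f'(x)\ne0$, then $f(x)$ is normal in every base independent of $a$.
\end{enumerate}
\end{theorem}

The maps $f(x)=rx$ with $r\in\Q$ show that neither condition on the derivative can be dropped. For $C^2$ diffeomorphisms, part~(ii) is Theorem~1.10 of Hochman and Shmerkin~\cite{HS15}, so there we only remove the regularity assumption. The main novelty is normality in the base $a$ itself.

In this base, normality was known when the digits come from independent choices. Dayan, Ganguly and Weiss treated irrational dilations of Bernoulli measures~\cite[Theorem~4]{DGW24}. Nonlinear images of self-similar measures were studied in~\cite{HS15,ACWW,BB25}, and polynomial images of independent digits with varying laws in~\cite{ManaiMixing}. For a general ergodic measure, the strongest earlier result we know is due to Hochman~\cite[Theorem~3]{Hoch18}. He showed that if $0<h(\mu)<1$ and $f\in C^1$ has a piecewise strictly monotone derivative, then the limit points of $\frac1N\sum_{n<N}(T_a^n\circ f)_*\mu$ have dimension at least $h(\mu)+\varepsilon$ for some $\varepsilon>0$. By Theorem~\ref{thm:main}, the only limit point is Lebesgue measure.

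We record three consequences.

\begin{cor}\label{cor:main}
Let $\mu$ be an ergodic measure with $0<h(\mu)<1$.
\begin{enumerate}[(a)]
\item For $\mu$-almost every $x$, every real number which is algebraic over $\Q(x)$ is absolutely normal or has the form $rx+c$ with $r$ rational and $c$ algebraic.
\item Let $f$ have a non-zero derivative at each point of a Borel set $S$ with $\mu(S)>0$. Suppose that the image of $\mu|_S$ under $f\bmod1$ is absolutely continuous with respect to some $T_b$-invariant probability measure. Then $\log b\in\Q$, and $f'(x)\in\Q$ for $\mu$-almost every $x\in S$.
\item No strictly convex or strictly concave function on a nonempty open interval $I$ maps $\calN\cap I$ into $\calN_a$.
\end{enumerate}
\end{cor}

Part~(a) is an analogue, for typical points, of the conjecture that algebraic irrationals are normal. Part~(b) answers a question of Hochman. He proved that there is an $n$ such that every diffeomorphism carrying a piece of $\mu$ non-singularly to $\mu$ has derivative in $\{\pm a^{k/n}:k\in\Z\}$ almost everywhere on that piece~\cite[Theorem~1.1]{Hoch12}. He asked whether a non-integral $a^{1/n}$ can be needed. By~(b), it never is. Part~(c) gives the exclusion of non-affine $C^2$ maps in~\cite{Manai} and assumes no second derivative.

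We next consider operations with several arguments, such as products and quotients. The arguments may depend on each other in any stationary way. Let $\mu$ be ergodic for multiplication by $a$ on $\T^d=[0,1)^d$, and put
\begin{equation}\label{eq:E}
 \Lambda:=\{k\in\Z^d:\ \text{the law of }k\cdot x\bmod1\text{ has entropy zero}\},
 \qquad E:=\Lambda^\perp\subset\R^d.
\end{equation}
The rational subspace $E$ consists of the directions which carry the entropy of $\mu$. It is non-zero exactly when $h(\mu)>0$. We call $\gamma\in\R^d$ \emph{resonant} if $\gamma\cdot v\in\Q$ for all $v\in E\cap\Z^d$.

\begin{theorem}\label{thm:several}
Let $\mu$ be an ergodic measure on $\T^d$, and let $f$ be a real Borel function on an open subset of $\R^d$. The following holds for $\mu$-almost every $x$ at which $f$ is differentiable.
\begin{enumerate}[(i)]
\item If $\nabla f(x)$ is not resonant, then $f(x)$ is absolutely normal.
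\item If $\nabla f(x)\notin E^\perp$, then $f(x)$ is normal in every base independent of $a$.
\end{enumerate}
\end{theorem}

For $d=1$ and $h(\mu)>0$ we have $E=\R$, so this contains Theorem~\ref{thm:main}. It also shows that the product of two irrational numbers whose digits are jointly ergodic with positive entropy is almost surely absolutely normal (Corollary~\ref{cor:product}).

As in~\cite{HS15,Hoch22}, a martingale argument reduces the theorem to the decay of conditional Fourier transforms. In those papers one averages over the scaling factors $b^na^{-\lfloor n\log b\rfloor}$, and for $b=a$ there is nothing to average over. We prove decay along $a^L\gamma$ for each single non-resonant $\gamma$. This is the main new step, and it occupies Section~\ref{sec:mult}. The theorems and the corollary are deduced in Section~\ref{sec:maps}.

It remains to ask what happens in base $a$ when the derivative is rational. Here the operations of Wall and Rauzy turn out to be the only ones which do not increase entropy.

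\begin{theorem}\label{thm:converse}
Let $\mu$ be an ergodic measure on $\T$ with $0<h(\mu)<1$, and let $f$ be as in Theorem~\ref{thm:main}. For $\mu$-almost every $x$ at which $f$ has a non-zero derivative, every measure in $\calV_a(f(x))$ has entropy at least $h(\mu)$. Equality holds for all of them if and only if
\[
 f(x)=rx+c\qquad\text{with}\quad r=f'(x)\in\Q\quad\text{and}\quad c\in\calD_a.
\]
\end{theorem}

Finally, we turn to zero entropy. Whether Host's theorem holds for all non-atomic invariant measures is open, and a positive answer would imply Furstenberg's $\times2,\times3$ conjecture. Density of typical orbits was recently proved by Hochman~\cite{Hoch26}. The corresponding extension of Theorem~\ref{thm:main}(i) is false, even for the square.

\begin{theorem}\label{thm:zero}
There is a non-atomic ergodic measure $\mu$ on $\T$ such that $x^2\notin\calN_a$ for $\mu$-almost every $x$.
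\end{theorem}

The example is a power series with stationary integer coefficients whose square has coefficients that stay bounded in probability. The last two theorems are proved in Section~\ref{sec:det}. All our results concern typical points. In particular, we do not decide whether an irrational number can be deterministic in every base, a question left open in~\cite{Manai}.

\section{Multiplicative operations}\label{sec:mult}

We write $e(t)=\exp(2\pi it)$, $\|t\|=\dist(t,\Z)$, and $\{t\}$ for the fractional part. The integer $[t]_m:=\lfloor a^m\{t\}\rfloor$ encodes the first $m$ digits of $\{t\}$. Shannon entropy is denoted by $H$, and $h(\mathcal A)$ is the entropy of an invariant $\sigma$-algebra $\mathcal A$.

We need three standard facts, for which we refer to~\cite{Dow11,Gla03}. Let $(\xi_j)_{j\in\Z}$ be a finite-valued stationary process which generates the $\sigma$-algebra $\mathcal B$, and let $\mathcal A$ be invariant with $h(\mathcal A)<\infty$.
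\begin{enumerate}[(E1)]
\item Pinsker's formula: $h(\mathcal A\vee\mathcal B)=h(\mathcal A)+H(\xi_1\mid \mathcal A,\ (\xi_j)_{j\le0})$.
\item If $h(\mathcal A\vee\mathcal B)=h(\mathcal A)+h(\mathcal B)$, then each $\xi_{n+1}$ is conditionally independent of $\mathcal A$ given $(\xi_j)_{j\le n}$. This is the case of equality in (E1).
\item The tail $\sigma$-algebra $\bigcap_n\sigma(\xi_j:j\le n)$ has entropy zero.
\end{enumerate}
We also use that multiplication by a non-zero integer does not change the entropy of a $T_a$-invariant measure on $\T$.

\subsection{The digit process}

Fix an ergodic measure $\mu$ on $\T^d$, and put $h=h(\mu)$ and $\Sigma=\{0,\dots,a-1\}^d$. The digits of a $\mu$-distributed point extend to a stationary ergodic process $(D_j)_{j\in\Z}$ with values in $\Sigma$. For $s\le t$ let
\[
 A_{s,t}:=\sum_{s<j\le t}D_ja^{t-j},\qquad A_n:=A_{0,n},\qquad
 R_s:=\sum_{j\ge1}D_{s+j}a^{-j},\qquad Y:=R_0.
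\]
Then $Y$ has law $\mu$, and
\begin{equation}\label{eq:split}
 a^{t-s}R_s=A_{s,t}+R_t,\qquad A_{n+m}=a^mA_n+A_{n,n+m}.
\end{equation}
Let $\nu_n$ be the conditional law of $(D_{n+1},D_{n+2},\dots)$ given $(D_j)_{j\le n}$. Our main object is the conditional Fourier transform of $R_n$,
\[
 \phi_n(\xi):=\int e\Bigl(\xi\cdot\sum_{j\ge1}w_ja^{-j}\Bigr)\,d\nu_n(w),\qquad\xi\in\R^d.
\]
It is bounded by $1$ and is Lipschitz in $\xi$ with constant $2\pi\sqrt d$. As in~\cite{Hoch22}, we treat $\nu_n$ as an additional coordinate. Thus $(D_n,\nu_n)_{n\in\Z}$ is the coordinate process on a compact metrizable sequence space $\Omega$ with shift $\sigma$ and ergodic law $\Prob$, and $\phi_n(\xi)$ is continuous on $\Omega\times\R^d$.

Since $\calN_b=\calN_{b^k}$, only two kinds of target base $b$ have to be considered:
\[
 \text{(I)}\quad b=a,\qquad\qquad\text{(II)}\quad b>a\ \text{ and $b$ is independent of $a$}.
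\]
To treat both at once, we keep track of the position of the powers of $b$ among the powers of $a$. Put $\alpha=\log b\ge1$. A \emph{phase joining} is a probability measure $\bP$ on $\Omega\times[0,\alpha)$ which has first marginal $\Prob$ and is invariant under
\[
 \sigma(\omega,u):=(\sigma\omega,\ u-1\bmod\alpha).
\]
In case (I) we require in addition that $u=0$ almost surely. In case (II) the rotation is irrational, so $u$ is uniformly distributed. Given $\gamma\in\R^d$, set
\begin{equation}\label{eq:gamman}
 u_n:=u-n\bmod\alpha,\qquad\gamma_n:=a^{u_n}\gamma.
\end{equation}
A reader interested only in the base $a$ may take $\bP=\Prob$ and $\gamma_n=\gamma$ throughout.

In this section, expectations and entropies refer to $\bP$, and $\calF_n$ is generated by $u$ and $(D_j)_{j\le n}$. Rotations have entropy zero. By (E2), $\nu_n$ is therefore also the conditional law of the future digits given $\calF_n$. In particular,
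\begin{equation}\label{eq:info}
 H(A_{n,n+m}\mid\calF_n)=mh,\qquad
 H(A_{n,n+m})-H(A_{n,n+m}\mid\calF_n)=o(m),
\end{equation}
where the left sides do not depend on $n$.

The following proposition is the goal of this section.

\begin{prop}\label{prop:decay}
Let $\bP$ be a phase joining. Suppose that $\gamma$ is not resonant in case \textup{(I)}, and that $\gamma\notin E^\perp$ in case \textup{(II)}. Then
\[
 M_L:=\E\,\bigl|\phi_{-L}(a^L\gamma_0)\bigr|^2\longrightarrow0\qquad(L\to\infty).
\]
\end{prop}

Since $\Prob$ is ergodic, almost every ergodic component of $\bP$ is again a phase joining. By dominated convergence, we may and do assume that $\bP$ is ergodic.

For independent digits, $\phi_n$ is a deterministic infinite product and the proposition is elementary, see~\cite[Section~2]{Manai}. In general no formula is available. The idea for $d=1$ and $b=a$ is as follows. If $M_L$ does not tend to zero, the argument of $\phi_{n}(a^L\gamma)$ must record $a^L\gamma A_n$ modulo one. On the other hand, $\phi_n(a^L\gamma)$ is close to a function of the most recent digits. It follows that $\calF_0$ and the $m$ digits \emph{after} time $n$ reveal the first $m$ digits of $\{\gamma A_n\}$. For irrational $\gamma$ these identify $A_n$. But by~\eqref{eq:info}, $m$ later digits carry only $o(m)$ information about earlier ones.

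\subsection{Reading earlier digits from later ones}

The first step makes no arithmetic assumption on $\gamma$.

\begin{lemma}\label{lem:read}
For every $\gamma\in\R^d$, the sequence $M_L$ decreases to a limit $M_\infty$. If $M_\infty>0$, then
\begin{equation}\label{eq:null}
 \sup_{n\ge0}H\bigl([\gamma_n\cdot A_n]_m\bigm|\calF_0\bigr)=o(m)\qquad(m\to\infty).
\end{equation}
\end{lemma}

\begin{proof}
Let $s\le s'\le T$ and put $\xi=a^{T-s'}\gamma_T$, which is $\calF_s$-measurable. By~\eqref{eq:split} and the tower property,
\[
 \phi_s(a^{T-s}\gamma_T)=\E\bigl[e(\xi\cdot A_{s,s'})\,\phi_{s'}(\xi)\bigm|\calF_s\bigr].
\]
Conditional expectation is an orthogonal projection. By stationarity we obtain
\begin{equation}\label{eq:pyth}
 \E\,\bigl|e(\xi\cdot A_{s,s'})\,\phi_{s'}(\xi)-\phi_s(a^{T-s}\gamma_T)\bigr|^2=M_{T-s'}-M_{T-s}.
\end{equation}
Hence $M_L$ is non-increasing. Taking $T=0$, we also see that $U_L:=|\phi_{-L}(a^L\gamma_0)|$ converges in $L^2$ to some $U$, with
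\[
 \E|U_L-U|^2\le M_L-M_\infty,\qquad\E U^2=M_\infty.
\]

\emph{Choice of parameters.} Assume $M_\infty>0$, and fix $\delta>0$ with $\bP(U>2\delta)>0$. Let $0<\varepsilon<1/4$. By ergodicity, there is a $J$ such that
\begin{equation}\label{eq:J}
 \bP\Bigl(\max_{0\le t<J}U\circ\sigma^t\le2\delta\Bigr)\le\varepsilon.
\end{equation}
Next choose $\eta>0$ with $8J\eta\le\varepsilon$ and $\sqrt\eta<\delta b^{-J-1}$, and then $L$ with $M_L-M_\infty\le\eta^2$. Finally, martingale convergence gives an integer $K$ and a function $\Phi$ of $u$ and $D_{-L-K+1},\dots,D_{-L}$ such that
\[
 \E\,\bigl|\Phi-\phi_{-L}(a^L\gamma_0)\bigr|^2\le\eta^2.
\]
None of these choices depends on $n$ or $m$.

\emph{Estimating the orbit of $\gamma_n\cdot A_n$.} Fix $n$ and $m$. Let $\theta=\gamma_n\cdot A_n$, and let $\calG$ be generated by $\calF_0$ and $D_{n+1},\dots,D_{n+m}$. Put $Q_t:=a^{t+u_{n+t}-u_n}$. These numbers are $\calF_0$-measurable, and~\eqref{eq:gamman} gives
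\[
 a^t\gamma_{n+t}=Q_t\gamma_n,\qquad Q_0=1,\qquad Q_{t+1}/Q_t\in\{1,b\},\qquad Q_t>a^t/b.
\]
For $L+K\le t\le m$, the random variables
\[
 v_t:=e\bigl(a^L\gamma_{n+t}\cdot A_{n,n+t-L}\bigr)\,\Phi\circ\sigma^{n+t},
 \qquad w_t:=\phi_0(a^{n+t}\gamma_{n+t})
\]
are $\calG$-measurable. We apply~\eqref{eq:pyth} with $s=0$, $s'=n+t-L$ and $T=n+t$. In this case $\xi\cdot A_{0,s'}=Q_t\theta+\xi\cdot A_{n,s'}$. The choice of $L$ and $\Phi$ therefore yields
\begin{equation}\label{eq:errors}
 \E\,\bigl|e(Q_t\theta)v_t-w_t\bigr|^2\le4\eta^2,\qquad
 \E\,\bigl||v_t|-U\circ\sigma^{n+t}\bigr|^2\le4\eta^2.
\end{equation}
For $L+K+J\le k\le m$, let $\tau$ be the first $t\in(k-J,k]$ which maximizes $|v_t|$. Since $Q_k/Q_\tau$ is an integer, we can define a $\calG$-measurable point of $\T$ by
\[
 z_k:=\frac{Q_k}{Q_\tau}\cdot\frac{\arg(w_\tau/v_\tau)}{2\pi}.
\]
We put $z_k=0$ if $v_\tau w_\tau=0$, and also for $0\le k<L+K+J$.

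Fix $k$ with $L+K+J\le k\le m$. By~\eqref{eq:J} and Chebyshev's inequality, the following holds outside an event of probability $\varepsilon+8J\eta\le2\varepsilon$. Some $t\in(k-J,k]$ has $U\circ\sigma^{n+t}>2\delta$, and both differences in~\eqref{eq:errors} have modulus at most $\sqrt\eta$ for every $t\in(k-J,k]$. Then $|v_\tau|\ge\delta$, and so $|e(Q_\tau\theta)-w_\tau/v_\tau|\le\sqrt\eta/\delta<1$. The arguments of these two numbers differ by at most $\frac\pi2\sqrt\eta/\delta$, which gives $\|Q_k\theta-z_k\|\le b^J\sqrt\eta/(4\delta)$. Hence
\begin{equation}\label{eq:guess}
 \bP\Bigl(\|Q_k\theta-z_k\|\ge\frac1{4b}\Bigr)\le2\varepsilon\qquad(L+K+J\le k\le m).
\end{equation}

\emph{Counting the corrections.} For $0\le k\le m$, put $\chi_k=-1$ if $\|Q_k\theta-z_k\|<1/(4b)$, and $\chi_k=\lfloor4b\{Q_k\theta\}\rfloor$ otherwise. Each $\chi_k$ takes at most $4b+1$ values. By~\eqref{eq:guess}, for $k\ge L+K+J$ we have $H(\chi_k)\le\psi(\varepsilon)$, where $\psi$ depends only on $a,b$ and tends to $0$ with $\varepsilon$.

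Given $\calG$ and $\chi_0,\dots,\chi_m$, each $Q_k\theta$ lies in a known arc of length at most $1/(2b)$. The difference $y$ of two possible values of $\theta$ thus satisfies $\|Q_ky\|\le1/(2b)$ for all $k\le m$. Multiplication by $b$ multiplies $\|\cdot\|$ by exactly $b$ on this range. It follows that $Q_m\|y\|=\|Q_my\|\le1/(2b)$, so that $\|y\|<a^{-m}$. This leaves at most three values for $[\theta]_m$. Consequently,
\[
 H([\theta]_m\mid\calG)\le m\,\psi(\varepsilon)+(L+K+J)\log(4b+1)+\log3.
\]

It remains to remove the later digits from the conditioning. The variable $[\theta]_m$ is $\calF_n$-measurable. By the symmetry of mutual information and~\eqref{eq:info},
\begin{align*}
 H([\theta]_m\mid\calF_0)-H([\theta]_m\mid\calG)
 &=H(A_{n,n+m}\mid\calF_0)-H(A_{n,n+m}\mid\calF_0,[\theta]_m)\\
 &\le H(A_{n,n+m})-H(A_{n,n+m}\mid\calF_n)=o(m).
\end{align*}
Both bounds are uniform in $n$. Since $\varepsilon$ was arbitrary,~\eqref{eq:null} follows.
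\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}: one variable in base \texorpdfstring{$a$}{a}}

The central case $d=1$, $b=a$ now takes only a few lines, so we give it separately. Non-resonance means here that $h>0$ and $\gamma\notin\Q$. Let $q<q'$ be consecutive denominators of convergents of $\gamma$, and choose $n$ with $a^n\le q'<a^{n+1}$. Every integer $v$ with $0<|v|<a^n$ satisfies
\[
 \|v\gamma\|\ge\|q\gamma\|>\frac1{2q'}>a^{-n-2}.
\]
Hence $[\gamma A_n]_{n+2}$ determines $A_n$, and its entropy given $\calF_0$ equals $nh$. This happens for infinitely many $n$. So~\eqref{eq:null} fails, and $M_\infty=0$.\qed

\subsection{Proof of Proposition~\ref{prop:decay}: the general case}

In several variables, $[\gamma\cdot A_n]_{Cn}$ need not determine $A_n$, even for large $C$. We find out which linear forms in $A_n$ it does determine. The tools are familiar from the dimension theory of projections. Semicontinuity of entropy goes back to~\cite{HS12}. Separation at exponential scales was used for irrational projections in~\cite{Hoch14} and for ergodic measures in~\cite{JR21}. Passing to a limit of approximate integer relations is an idea from~\cite{Rap22}. We need none of the theorems of these papers.

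For $\ell\in\R^d$ put
\[
 G_n(\ell):=H\bigl(\lfloor\ell\cdot A_n\rfloor\bigm|\calF_0\bigr),\qquad
 V:=\{\ell\in\R^d:\ G_n(\ell)=o(n)\}.
\]
By~\eqref{eq:info}, $\ell\in V$ is equivalent to $H(\lfloor\ell\cdot A_n\rfloor)=o(n)$.

\begin{lemma}\label{lem:V}
The set $V$ is a linear subspace with $V\cap\Z^d=\Lambda$. If unit vectors $\ell_i$ converge to $\ell$, and $G_{n_i}(\ell_i)=o(n_i)$ for some $n_i\to\infty$, then $\ell\in V$.
\end{lemma}

\begin{proof}
The integer parts of two numbers determine the integer part of a fixed linear combination up to boundedly many values. So $V$ is linear. For $k\in\Z^d$ we have $a^nk\cdot Y=k\cdot A_n+O(1)$, and $k\cdot Y$ is bounded. Hence $k\cdot A_n$ and $[k\cdot Y]_n$ determine each other up to boundedly many values. This gives $V\cap\Z^d=\Lambda$.

Let $|\ell|=1$. By~\eqref{eq:split}, $\lfloor\ell\cdot A_{n+m}\rfloor$ determines $\lfloor\ell\cdot A_n\rfloor$ up to boundedly many values. Given $\calF_n$, it also determines $\lfloor\ell\cdot A_{n,n+m}\rfloor$ up to two values. The chain rule gives
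\[
 G_{n+m}(\ell)\ge G_n(\ell)+H\bigl(\lfloor\ell\cdot A_{n+m}\rfloor\bigm|\calF_n\bigr)-O(1)
 \ge G_n(\ell)+G_m(\ell)-c,
\]
where $c$ depends only on $a$ and $d$. By induction, $G_N(\ell)\ge\lfloor N/m\rfloor(G_m(\ell)-c)$.

Applying this to $\ell_i$ with $N=n_i$, we get $\limsup_iG_m(\ell_i)\le c$ for each fixed $m$. For large $i$ we have $|(\ell_i-\ell)\cdot A_m|\le1$, so $G_m(\ell)\le c+\log3$. This holds for all $m$, and hence $\ell\in V$.
\end{proof}

The next lemma replaces continued fractions.

\begin{lemma}\label{lem:dio}
Let $W\subset\R^{d+1}$ be a subspace of dimension $w\le d$ which is not spanned by integer vectors, and let $c>0$. For infinitely many $n$, the vectors
\[
 z\in\Z^{d+1}\quad\text{with}\quad|z|\le ca^n,\quad\dist(z,W)\le ca^{-2dn}
\]
span a space of dimension less than $w$.
\end{lemma}

\begin{proof}
Suppose that for every large $n$ there are $w$ linearly independent such vectors. Their exterior product $\zeta_n$ is a non-zero integer vector of length $O(a^{wn})$. Its distance from the line $\bigwedge^wW$ is $O(a^{(w-1-2d)n})$. The parallelogram spanned by $\zeta_n$ and $\zeta_{n+1}$ therefore has area $O(a^{(2w-1-2d)n})=o(1)$. The square of this area is an integer, so it vanishes for large $n$.

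Thus the $\zeta_n$ are eventually non-zero integer multiples of one primitive vector. The distance of that vector from $\bigwedge^wW$ is at most that of any $\zeta_n$, hence zero. So $\zeta_n\in\bigwedge^wW$ for large $n$, and its $w$ integer factors span $W$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:resonant}
We have $V=E^\perp$. Moreover, if $H([\gamma\cdot A_n]_{2dn}\mid\calF_0)=o(n)$, then $\gamma$ is resonant.
\end{lemma}

\begin{proof}
Let $\gamma$ satisfy the entropy hypothesis. We claim that the graph
\[
 W:=\{(v,\gamma\cdot v):\ v\in V^\perp\}\subset\R^{d+1}
\]
is spanned by integer vectors.

Put $m=2dn$. For $\ell\in V$, the identity $a^m\ell\cdot A_n=\ell\cdot A_{n+m}-\ell\cdot A_{n,n+m}$ gives $H(\lfloor a^m\ell\cdot A_n\rfloor)=o(n)$. Let $Z_n$ be the tuple consisting of $[\gamma\cdot A_n]_m$ and the integers $\lfloor a^m\ell\cdot A_n\rfloor$, where $\ell$ runs through an orthonormal basis of $V$. Then $H(Z_n\mid\calF_0)=o(n)$.

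Suppose that two values of $A_n$ give the same $Z_n$, and let $v$ be their difference. Then $|v|=O(a^n)$ and $\dist(v,V^\perp)=O(a^{-m})$, and there is an integer $p$ with $|\gamma\cdot v-p|<a^{-m}$. So $(v,p)$ is one of the vectors in Lemma~\ref{lem:dio}, for a suitable constant $c$.

If the claim fails, then for infinitely many $n$ these differences $v$ span a space of dimension less than $\dim V^\perp$. For such $n$, choose a unit vector $\ell_n\in V^\perp$ orthogonal to all of them. Then $\ell_n\cdot A_n$ is a function of $Z_n$, so $G_n(\ell_n)=o(n)$. By Lemma~\ref{lem:V}, any limit point of the $\ell_n$ is a unit vector in $V\cap V^\perp$. This is impossible, and the claim follows.

Let now $(v_i,p_i)$ be integer vectors spanning $W$. The $v_i$ span $V^\perp$, so $V$ is also spanned by integer vectors. Since $V\cap\Z^d=\Lambda$, we get $V^\perp=E$. This conclusion holds unconditionally, because $\gamma=0$ satisfies the hypothesis. Finally, $\gamma\cdot v_i=p_i\in\Z$, and every $v\in E\cap\Z^d$ is a rational combination of the $v_i$. Hence $\gamma$ is resonant.
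\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Suppose that $M_\infty>0$, so that~\eqref{eq:null} holds. In case (I), Lemma~\ref{lem:resonant} shows that $\gamma$ is resonant.

In case (II), put $m=2dn$. The variable $a^{u_n}$ has a fixed bounded density on $[1,b)$. Hence $\bP(\|a^{u_n}s\|\le a^{-m})=O(a^{-m})$, uniformly over real $s$ with $|s|\ge1$. We apply this to $s=\gamma\cdot v$, where $v$ is one of the $O(a^{dn})$ differences of two values of $A_n$. Outside an $\calF_0$-measurable event of probability $O(a^{-dn})$, every such $v$ with $\|\gamma_n\cdot v\|\le a^{-m}$ satisfies $|\gamma\cdot v|<1$. There, $[\gamma_n\cdot A_n]_m$ determines $\lfloor\gamma\cdot A_n\rfloor$ up to two values. Therefore
\[
 G_n(\gamma)\le H\bigl([\gamma_n\cdot A_n]_m\bigm|\calF_0\bigr)+\log2+O(na^{-dn})=o(n),
\]
and $\gamma\in V=E^\perp$. In both cases we have contradicted the assumption on $\gamma$.
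\end{proof}

\section{Differentiable maps}\label{sec:maps}

We return to the space $(\Omega,\Prob)$, where $\calF_n$ is generated by $(D_j)_{j\le n}$. We use the following form of the strong law. If the $\Delta_n$ are uniformly bounded and $\E|\sum_{n<N}\Delta_n|^2=O(N)$, then $\frac1N\sum_{n<N}\Delta_n\to0$ almost surely. Along the squares this follows from the Borel--Cantelli lemma, and boundedness fills the gaps.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:several}}

The points where $f$ is differentiable form a Borel set, on which $f$ is continuous and $\nabla f$ is Borel. We first replace $f$ by affine maps which depend only on the digits already seen.

\begin{lemma}\label{lem:linear}
Let $f$ be differentiable at each point of a Borel set $S\subset[0,1)^d$, and let $\varepsilon>0$. There is a compact set $F\subset S$ with $\mu(S\setminus F)<\varepsilon$ on which $\nabla f$ is continuous, and there are functions $c_m\in\R$ and $g_m\in\nabla f(F)\cup\{0\}$ of $D_1,\dots,D_m$, such that on the event $\{Y\in F\}$
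\[
 f(Y)=c_m+a^{-m}g_m\cdot R_m+o(a^{-m}),\qquad g_m\longrightarrow\nabla f(Y).
\]
\end{lemma}

\begin{proof}
By the theorems of Lusin and Egorov, we can choose $F$ so that $\nabla f$ is continuous on $F$ and
\[
 f(y)=f(x)+\nabla f(x)\cdot(y-x)+o(|y-x|)
\]
holds uniformly for $x,y\in F$. Select a point of $F$ in each $a$-adic cube which meets $F$. If the cube $a^{-m}(A_m+[0,1)^d)$ has the selected point $x$, put $g_m=\nabla f(x)$ and $c_m=f(x)+g_m\cdot(a^{-m}A_m-x)$. If the cube misses $F$, put $g_m=0$ and $c_m=0$. The assertions follow from $Y=a^{-m}(A_m+R_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Fix a base $b$ of type (I) or (II), an integer $k\ne0$, and a set $F$ as in Lemma~\ref{lem:linear}. Non-resonant vectors lie outside $E^\perp$, and both properties are preserved under multiplication by $k$. By Weyl's criterion, it suffices to show that
\[
 W_N:=\frac1N\sum_{n<N}e\bigl(kb^nf(Y)\bigr)\longrightarrow0
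\]
almost surely on the event that $Y\in F$ and $k\nabla f(Y)$ satisfies the hypothesis of Proposition~\ref{prop:decay}.

Let $u_j^*:=-j\bmod\alpha$ and $s_n:=\lfloor n\alpha\rfloor$. The sequence $s_n$ is strictly increasing, and $b^n=a^{s_n+u^*_{s_n}}$. Fix $L\ge0$. For all $n$ with $m_n:=s_n-L\ge0$, put
\[
 \xi_n:=ka^{L+u^*_{s_n}}g_{m_n},\qquad
 Z_n:=e\bigl(kb^nc_{m_n}+\xi_n\cdot R_{m_n}\bigr),\qquad
 \Delta_n:=Z_n-\E[Z_n\mid\calF_{m_n}].
\]
By Lemma~\ref{lem:linear}, $e(kb^nf(Y))-Z_n\to0$ on $\{Y\in F\}$. Moreover,
\[
 \bigl|\E[Z_n\mid\calF_{m_n}]\bigr|=|\phi_{m_n}(\xi_n)|.
\]
The $\xi_n$ are uniformly bounded. So for $n<n'$, the variable $\Delta_n$ differs from an $\calF_{m_{n'}}$-measurable one by $O(a^{n-n'})$. It follows that $|\E\Delta_n\overline{\Delta_{n'}}|=O(a^{n-n'})$, and the strong law applies to $(\Delta_n)$.

Now fix a point $\omega$ of the event under consideration which is generic for $\Prob$ and at which this strong law holds for every $L$. Put $\gamma=k\nabla f(Y(\omega))$. We use the Lipschitz property of $\phi_n$, the convergence of $g_m$, and the Cauchy--Schwarz inequality. For every $L$ they give
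\begin{equation}\label{eq:weylbound}
 |W_N|^2\le\frac1N\sum_{n<N}\bigl|\phi_{s_n-L}(a^{L+u^*_{s_n}}\gamma)\bigr|^2+o(1)
 \le\frac1N\sum_{j<s_N}\bigl|\phi_{j-L}(a^{L+u^*_j}\gamma)\bigr|^2+o(1).
\end{equation}

Choose a sequence of $N$ along which $|W_N|$ tends to its upper limit, and along which the measures
\[
 \frac1{s_N}\sum_{j<s_N}\delta_{(\sigma^j\omega,\,u_j^*)}
\]
converge on the compact space $\Omega\times\R/\alpha\Z$. Since $\omega$ is generic, the limit is a phase joining $\bP$. The function $|\phi_{-L}(a^{L+u}\gamma)|^2$ is continuous except at $u=0$. In case (II) this set is $\bP$-null, and in case (I) the coordinate $u$ is constant. So the right side of~\eqref{eq:weylbound} converges to $\alpha M_L$, where $M_L$ is formed with $\bP$ and $\gamma$.

We have shown that $\limsup|W_N|^2\le\alpha M_L$ for every $L$. Both $\bP$ and $\gamma$ depend on $\omega$, but Proposition~\ref{prop:decay} holds for every phase joining and every admissible $\gamma$. Letting $L\to\infty$ gives $W_N\to0$.
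\end{proof}

Theorem~\ref{thm:main} is the case $d=1$.

\subsection{Proof of Corollary~\ref{cor:main} and an application to products}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An ergodic measure of positive entropy has no atoms, so countable sets may be ignored.

(a) We may assume that $x$ is transcendental. If $y\in\R$ is algebraic over $\Q(x)$, there is an integer polynomial $P$ with $P(x,y)=0$ and $\partial_yP(x,y)\ne0$. In a suitable rectangle with rational corners around $(x,y)$, the zero set of $P$ is the graph of an analytic function $f$. Only countably many functions arise in this way. Unless $f'$ is a rational constant, it takes rational values at only countably many points, and Theorem~\ref{thm:main} applies. If $f(t)=rt+c$ with $r\in\Q$, then $c$ is algebraic, because for rational $t$ the number $f(t)$ is an isolated zero of $P(t,\cdot)$.

(b) Let $\nu$ be the $T_b$-invariant measure. If the conclusion fails, Theorem~\ref{thm:main} gives a compact set $S'\subset S$ with $\mu(S')>0$ and $f(S')\subset\calN_b$. Since $\mu$ is singular, we may take $S'$ Lebesgue null. Then $f(S')$ is compact and Lebesgue null, as $f$ is differentiable on $S'$. By the ergodic theorem, the restriction of $\nu$ to $\calN_b$ is a multiple of Lebesgue measure. So $f(S')\bmod1$ is $\nu$-null, which contradicts absolute continuity.

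(c) Following~\cite{Manai}, we pass to the inverse. After shrinking $I$, the function $f$ is strictly monotone. Choose rationals $r$ and $s>0$ with $[r,r+s]\subset f(I)$. The function $g(t)=f^{-1}(r+st)$ is strictly convex or strictly concave. Outside a countable set its derivative exists and is irrational. Thus $g(t)\in\calN\cap I$ for $\mu$-almost every $t$, while $f(g(t))=r+st\notin\calN_a$ by~\eqref{eq:WR}.
\end{proof}

\begin{cor}\label{cor:product}
Let $\mu$ be an ergodic measure on $\T^2$ with positive entropy and non-atomic marginals. Then $xy$ is absolutely normal for $\mu$-almost every $(x,y)$.
\end{cor}

\begin{proof}
The gradient of the product is $(y,x)$. Choose a non-zero $(p,q)\in E\cap\Z^2$. By Theorem~\ref{thm:several}, it suffices to show that $qx+py$ is almost surely irrational. This is clear if $pq=0$. If $pq\ne0$, then $(q,p)$ is not orthogonal to $E$, so $(q,p)\notin\Lambda$. The law of $qx+py\bmod1$ is then ergodic with positive entropy, and has no atoms.
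\end{proof}

\section{Deterministic numbers}\label{sec:det}

\subsection{Proof of Theorem~\ref{thm:converse}: rational derivatives}

If $f'(x)=r$, the remainder $f(x)-rx$ has derivative zero. Its digits are then decided long before the digits of $x$ in the same positions. This makes the entropies of the two numbers additive, which is a weak form of independence~\cite{Berg75}. The resulting growth of entropy under addition is related to the theorem of Lindenstrauss, Meiri and Peres on convolutions~\cite{LMP99}.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
At almost every point with irrational derivative, $f(x)$ is $a$-normal, and its only limit measure has entropy $1>h$. It remains to consider the set $S=\{f'=p/q\}$ for a fixed non-zero rational $p/q$. Multiplication by $q$ maps $\calV_a(y)$ onto $\calV_a(qy)$ and preserves entropy. Replacing $f$ by $qf$, we may assume that $q=1$.

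Put $c=f(Y)-pY$. We apply Lemma~\ref{lem:linear} to $f(x)-px$ on $S$. It is then enough to argue on an event $\{Y\in F\}$ on which $c=c_n+o(a^{-n})$, with $\calF_n$-measurable $c_n$. For a generic $\omega$ in this event, let $\bP$ be any weak limit point of
\[
 \frac1N\sum_{n<N}\delta_{(\sigma^n\omega,\ (a^{n+j}c)_{j\in\Z})}
\]
on $\Omega\times\T^\Z$. It is shift-invariant with first marginal $\Prob$. The new coordinates $C_j$ satisfy $C_{j+1}=aC_j$. Put $X_j:=pR_j+C_j\in\T$, and let $\calY$, $\calC$ and $\calX$ be generated by the processes $(D_j)$, $(C_j)$ and $(X_j)$. As $\bP$ varies, the law of $X_0$ runs through $\calV_a(f(Y))$, and the law of $C_0$ through $\calV_a(c)$. Their entropies are $h(\calX)$ and $h(\calC)$. So we have to prove that, for almost every $\omega$ and every $\bP$,
\begin{equation}\label{eq:goal}
 h(\calX)\ge h,\qquad\text{with equality if and only if }h(\calC)=0.
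\end{equation}

Let $\pi_n(i)=\nu_n\{w:w_1=i\}$. Fix a digit $i$, integers $j\ge0$ and $k$, and a word $v$ of length $j+1$. The variables
\[
 \1_{\{D_{n-j}\cdots D_n=v\}}\ e(ka^{n-j}c_n)\,\bigl(\1_{\{D_{n+1}=i\}}-\pi_n(i)\bigr)
\]
are bounded martingale differences, so their averages tend to zero almost surely. On $\{Y\in F\}$ we may replace $c_n$ by $c$. There are countably many choices of $i,j,k,v$. So almost surely, under every $\bP$, the variable $\1_{\{D_1=i\}}-\pi_0(i)$ is orthogonal to all functions $\1_{\{D_{-j}\cdots D_0=v\}}e(kC_{-j})$. Since $C_{-j}$ determines all later $C_n$, this means that $\pi_0$ is the conditional law of $D_1$ given $\calC$ and $(D_j)_{j\le0}$. By (E1), $h(\calY\vee\calC)=h+h(\calC)$.

The process $(pR_j\bmod1)$ is $\calX\vee\calC$-measurable, and it is a factor of $\calY$ of full entropy $h$. Hence $\calY$ adds no entropy to $\calX\vee\calC$, and
\begin{equation}\label{eq:additive}
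 h(\calX\vee\calC)=h(\calY\vee\calC)=h+h(\calC).
\end{equation}
This gives $h\le h(\calX)\le h+h(\calC)$. To finish the proof of~\eqref{eq:goal}, we assume that $h(\calX)=h$ and show that $h(\calC)=0$.

The digits $\xi_j=\lfloor a\{C_j\}\rfloor$ generate $\calC$. Let $\Pi=\bigcap_n\sigma(\xi_j:j\le n)$. By~\eqref{eq:additive}, (E2) applies to $(\xi_j)$ with $\mathcal A=\calX$ and with $\mathcal A=\calY$. So if a bounded variable $Z$ is measurable with respect to $\calX$ or to $\calY$, then $\E[Z\mid(\xi_j)_{j\le n}]$ does not depend on $n$, and $\E[Z\mid\calC]$ is $\Pi$-measurable.

The law of $pY\bmod1$ has entropy $h<1$. Hence there is an integer $k\ne0$ with $\kappa:=\E\,e(kpY)\ne0$. For each $j$, both
\[
 \Psi_j:=\E[e(kpR_j)\mid\calC]\qquad\text{and}\qquad
 e(kC_j)\Psi_j=\E[e(kX_j)\mid\calC]
\]
are $\Pi$-measurable. The digit process is ergodic, so $\frac1N\sum_{j<N}\Psi_{-j}\to\kappa$ in $L^2(\bP)$. Thus $\bP$-almost surely there is a $j\ge0$ with $\Psi_{-j}\ne0$. For the first such $j$ we recover $e(kC_{-j})$ by division, and its $a^j$-th power is $e(kC_0)$. So $e(kC_0)$ is $\Pi$-measurable. By (E3), the law of $kC_0$ has entropy zero, and hence $h(\calC)=0$.
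\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}: a square which is not normal}

We look for a stationary integer sequence whose convolution with itself stays small. Put $r_k=2^{2^{k+3}}$ and $q_k=r_0\cdots r_{k-1}$ for $k\ge0$, so that $q_0=1$ and $q_k\le r_k$. The building block is the function $p_k$ on $\Z/r_k\Z$ with
\[
 p_k(0)=1-\frac{r_k}2,\qquad p_k(i)=1\quad(i\ne0).
\]
Its cyclic convolution square is concentrated at one point:
\begin{equation}\label{eq:perfect}
 \sum_{i\bmod r_k}p_k(i)p_k(\rho-i)=0\qquad(\rho\not\equiv0\bmod r_k).
\end{equation}

Let $\omega$ be a Haar distributed element of the odometer $\varprojlim\Z/q_k\Z$. We write its elements as $w=\sum_kw_kq_k$ with digits $0\le w_k<r_k$. By $w^{(k)}$ we mean the sequence $(w_k,w_{k+1},\dots)$, regarded as an element of the odometer with radices $r_k,r_{k+1},\dots$. On that odometer we define
\[
 s_k(v):=\prod_{j\ge k}p_j(v_j),\qquad\text{and we put }s:=s_0.
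\]
Since $\sum1/r_k<\infty$, almost surely only finitely many factors differ from $1$ at each of the points $\omega^{(k)}+i$ with $i\in\Z$. These are the only arguments we use. We will study the power series with coefficients $s(\omega+i)$, whose square has the coefficients
\[
 c_n:=\sum_{i=0}^ns(\omega+i)\,s(\omega+n-i).
\]
Call a digit $w_j$ \emph{central} if $2\le w_j\le r_j-2$.

\begin{lemma}\label{lem:small}
Let $n\ge0$ and $K\ge1$. Suppose that all digits of index at least $K-1$ of $\omega$, $\omega+n$ and $2\omega+n$ are central. Then $|c_n|\le2q_K^3$.
\end{lemma}

\begin{proof}
Let $w=2\omega+n$, so that $c_n=\sum_{\omega\le u\le\omega+n}s(u)s(w-u)$. For $k\ge K$ put
\[
 P_k=\omega^{(k)},\qquad Q_k=(\omega+n)^{(k)},\qquad W_k=w^{(k)}.
\]
Then $W_k-P_k-Q_k\in\{0,1\}$, and $Q_k-P_k$ is a non-negative integer. Central digits stop carries. Hence $Q_k=P_k$ for large $k$, and
\begin{equation}\label{eq:ones}
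 s_k=1\quad\text{at the points }P_k,\ P_k\pm1,\ Q_k,\ Q_k\pm1.
\end{equation}
Define
\[
 \Delta_k(I):=s_k(I)\bigl(s_k(W_k-I)-s_k(W_k-I-1)\bigr),\qquad
 \Sigma_k:=\sum_{P_k\le I<Q_k}\Delta_k(I).
\]

We first sum $s(u)s(w-u)$ over a full block $u=q_KI+i$ with $0\le i<q_K$. Depending on $i$, the element $(w-u)^{(K)}$ equals $W_K-I$ or $W_K-I-1$. So the block sum has the form
\[
 s_K(I)\bigl(\beta\,s_K(W_K-I)+\beta'\,s_K(W_K-I-1)\bigr),
 \qquad\beta+\beta'=\sum_{0\le i<q_K}\ \prod_{j<K}p_j(i_j)\,p_j((w-i)_j),
\]
with $\beta,\beta'$ independent of $I$. In the last expression, sum first over the top digit $i_{K-1}$. This produces~\eqref{eq:perfect} with $\rho=w_{K-1}$ or $\rho=w_{K-1}-1$, and neither is zero. Hence $\beta'=-\beta$, and the block sum is $\beta\Delta_K(I)$.

It follows that $c_n$ differs from $\beta\Sigma_K$ by two sums over parts of the blocks $I=P_K$ and $I=Q_K$. Each has at most $q_K$ terms, and by~\eqref{eq:ones} each term has modulus at most $q_K^2$. It remains to prove that $\Sigma_K=0$. Since $\Sigma_k$ is an empty sum for large $k$, it is enough to show that $\Sigma_k=\Sigma_{k+1}$ for $k\ge K$.

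Write $r=r_k$ and $\rho=w_k\ge2$. Separating the indices $i\le\rho$ from the indices $i>\rho$, we find
\[
 \sum_{0\le i<r}s_k(rJ+i)\,s_k(W_k-rJ-i)=(\rho+1-r)\,\Delta_{k+1}(J).
\]
The same formula holds with $W_k-1$ and $\rho-1$ in place of $W_k$ and $\rho$. Subtracting the two gives $\sum_{0\le i<r}\Delta_k(rJ+i)=\Delta_{k+1}(J)$. Therefore
\[
 \Sigma_k-\Sigma_{k+1}=\sum_{rQ_{k+1}\le I<Q_k}\Delta_k(I)-\sum_{rP_{k+1}\le I<P_k}\Delta_k(I).
\]
In the last sum we have $s_k(I)=1$, except at $I=rP_{k+1}$. At that point the second factor of $\Delta_k(I)$ vanishes, because $p_k(\rho)=p_k(\rho-1)$. So the sum telescopes to
\[
 s_k(W_k-rP_{k+1})-s_k(W_k-P_k)=s_{k+1}(W_{k+1}-P_{k+1})-s_k(W_k-P_k),
\]
which is zero by~\eqref{eq:ones}. The other sum vanishes for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
The elements $\omega$ and $\omega+n$ are Haar distributed, and the law of $2\omega+n$ has density at most $2$. So the probability that one of their three digits of index $j$ is not central is at most $12/r_j$. The least admissible $K$ in Lemma~\ref{lem:small} is therefore almost surely finite, and it equals $k\ge2$ with probability at most $12/r_{k-2}$. Since $q_k^3\le r_{k-2}^{12}$, we obtain
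\begin{equation}\label{eq:moment}
 C_0:=\sup_{n\ge0}\E|c_n|^{1/24}<\infty.
\end{equation}
Choose a power $B=a^N$ with $C_0/(B^{1/24}-1)\le1/8$, and define
\[
 X(\omega):=\sum_{i\ge0}s(\omega+i)B^{-i}.
\]
We have $|s(\omega)|\le s(\omega)^2=c_0$. By~\eqref{eq:moment}, the series converges absolutely almost surely, and $\E|X|^{1/24}<\infty$. Moreover, $X(\omega+1)=BX(\omega)-Bs(\omega)$. So the law $\mu_0$ of $\{X\}$ is a $T_B$-invariant factor of the odometer. It is ergodic with entropy zero, and $X\in\calD_B$ almost surely.

\emph{The square is not normal.} We have $B^nX^2\equiv\sum_{j\ge1}c_{n+j}B^{-j}$ modulo one. Hence, for all $n\ge0$,
\[
 \E\|B^nX^2\|\le\E\|B^nX^2\|^{1/24}\le C_0\sum_{j\ge1}B^{-j/24}\le\frac18.
\]
For a $B$-normal number $y$, the averages of $\|B^ny\|$ tend to $1/4$. By dominated convergence, $X^2\notin\calN_B$ with positive probability. Since $X\in\calD_B$, the equivalence~\eqref{eq:WR} shows that
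\begin{equation}\label{eq:shiftsquare}
 (iX+j)^2\in\calN_B\quad\Longleftrightarrow\quad X^2\in\calN_B\qquad(i,j\in\Z,\ i\ne0).
\end{equation}
In particular, the event $\{X^2\notin\calN_B\}$ is invariant under $\omega\mapsto\omega+1$. So it has probability one.

\emph{The measure $\mu_0$ has no atoms.} Otherwise it is carried by a periodic orbit, and $X$ takes values in a discrete subgroup of $\R$. Translation is continuous in measure and $q_k\to0$ in the odometer. So $\delta_k(\omega):=X(\omega+q_k)-X(\omega)$ tends to zero in probability, and discreteness gives $\Prob(\delta_k=0)\to1$.

On the other hand, with probability tending to one, all digits of $\omega$ of index at least $k$ are central. Let $0\le t<q_{k+1}$ satisfy $\omega+t\equiv-q_k\bmod q_{k+1}$. The difference $s(u+q_k)-s(u)$ vanishes unless $u_k\in\{r_k-1,0\}$. Evaluating it on the first two blocks where this occurs, we get
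\[
 B^t\delta_k(\omega)=-\frac{r_k}2\,(1-B^{-q_k})\prod_{j<k}\Bigl(\sum_{0\le i<r_j}B^{-iq_j}-\frac{r_j}2\Bigr)
 +B^{-q_{k+1}}\delta_k(\omega+t+q_{k+1}).
\]
The first term has modulus at least $1$. By Markov's inequality and a union bound over $t$, the second has modulus less than $1$ outside an event of probability $O(q_{k+1}B^{-q_{k+1}/24})$. So $\Prob(\delta_k=0)\to0$, a contradiction.

Finally, put $\mu=\frac1N\sum_{j<N}(T_a^j)_*\mu_0$. This measure is $T_a$-invariant, ergodic and non-atomic. Almost every one of its points has the form $x=a^jX-\lfloor a^jX\rfloor$ with $X\in\calD_B$ and $X^2\notin\calN_B$. By~\eqref{eq:shiftsquare}, $x^2\notin\calN_B=\calN_a$.
\end{proof}

\paragraph{AI Declaration.}
The arguments and the text of this paper were produced by a language model.

\begin{thebibliography}{99}

\bibitem{ACWW}
A. Algom, Y. Chang, M. Wu and Y.-L. Wu.
\emph{Van der Corput and metric theorems for geometric progressions for self-similar measures.}
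arXiv:2401.01120.

\bibitem{BB25}
S. Baker and A. Banaji.
\emph{Polynomial Fourier decay for fractal measures and their pushforwards.}
Math. Ann. \textbf{392} (2025), 209--261.

\bibitem{Berg75}
K. R. Berg.
\emph{Independence and additive entropy.}
Proc. Amer. Math. Soc. \textbf{51} (1975), 366--370.

\bibitem{BD25}
V. Bergelson and T. Downarowicz.
\emph{On preservation of normality and determinism under arithmetic operations.}
Preprint, arXiv:2506.12929, 2025.

\bibitem{Borel09}
\'E. Borel.
\emph{Les probabilit\'es d\'enombrables et leurs applications arithm\'etiques.}
Rend. Circ. Mat. Palermo \textbf{27} (1909), 247--271.

\bibitem{Bug12}
Y. Bugeaud.
\emph{Distribution modulo one and Diophantine approximation.}
Cambridge University Press, 2012.

\bibitem{Cass59}
J. W. S. Cassels.
\emph{On a problem of Steinhaus about normal numbers.}
Colloq. Math. \textbf{7} (1959), 95--101.

\bibitem{DGW24}
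Y. Dayan, A. Ganguly and B. Weiss.
\emph{Random walks on tori and normal numbers in self-similar sets.}
Amer. J. Math. \textbf{146} (2024), 467--493.

\bibitem{Dow11}
T. Downarowicz.
\emph{Entropy in dynamical systems.}
Cambridge University Press, 2011.

\bibitem{Gla03}
E. Glasner.
\emph{Ergodic theory via joinings.}
American Mathematical Society, 2003.

\bibitem{Hoch12}
M. Hochman.
\emph{Geometric rigidity of $\times m$ invariant measures.}
J. Eur. Math. Soc. \textbf{14} (2012), 1539--1563.

\bibitem{Hoch14}
M. Hochman.
\emph{On self-similar sets with overlaps and inverse theorems for entropy.}
Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{Hoch18}
M. Hochman.
\emph{Smooth symmetries of $\times a$-invariant sets.}
J. Mod. Dyn. \textbf{13} (2018), 187--197.

\bibitem{Hoch22}
M. Hochman.
\emph{A short proof of Host's equidistribution theorem.}
Israel J. Math. \textbf{251} (2022), 527--539.

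\bibitem{Hoch26}
M. Hochman.
\emph{Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy.}
Preprint, arXiv:2609.21481, 2026.

\bibitem{HS12}
M. Hochman and P. Shmerkin.
\emph{Local entropy averages and projections of fractal measures.}
Ann. of Math. \textbf{175} (2012), 1001--1059.

\bibitem{HS15}
M. Hochman and P. Shmerkin.
\emph{Equidistribution from fractal measures.}
Invent. Math. \textbf{202} (2015), 427--479.

\bibitem{Host95}
B. Host.
\emph{Nombres normaux, entropie, translations.}
Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem{JR21}
T. Jordan and A. Rapaport.
\emph{Dimension of ergodic measures projected onto self-similar sets with overlaps.}
Proc. London Math. Soc. \textbf{122} (2021), 191--206.

\bibitem{Lin01}
E. Lindenstrauss.
\emph{$p$-adic foliation and equidistribution.}
Israel J. Math. \textbf{122} (2001), 29--42.

\bibitem{LMP99}
E. Lindenstrauss, D. Meiri and Y. Peres.
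\emph{Entropy of convolutions on the circle.}
Ann. of Math. \textbf{149} (1999), 871--904.

\bibitem{ManaiMixing}
C. Manai.
\emph{Digit mixing under polynomial maps.}
Preprint, arXiv:2606.08325, 2026.

\bibitem{Manai}
C. Manai.
\emph{On normality preserving operations.}
Preprint, arXiv:2609.24665, 2026.

\bibitem{Rap22}
A. Rapaport.
\emph{Proof of the exact overlaps conjecture for systems with algebraic contractions.}
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1357--1377.

\bibitem{Rauzy76}
G. Rauzy.
\emph{Nombres normaux et processus d\'eterministes.}
Acta Arith. \textbf{29} (1976), 211--225.

\bibitem{Schmidt60}
W. M. Schmidt.
\emph{On normal numbers.}
Pacific J. Math. \textbf{10} (1960), 661--672.

\bibitem{Wall49}
D. D. Wall.
\emph{Normal numbers.}
Ph.D. thesis, University of California, Berkeley, 1949.

\end{thebibliography}
\end{document}
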